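# A continuous function whose Fourier series has no uniformly convergent rearrangement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ulyanov asked in 1964 whether the Fourier series of every continuous periodic function can be rearranged to converge uniformly. We show that the answer is no. For a generic continuous function, every rearrangement has partial sums that are unbounded in the uniform norm. Quantitatively, there are trigonometric polynomials of degree at most $N$, bounded by $1$, for which every ordering of the terms has a partial sum of norm at least $c\log\log\log N$. The negative answer extends to Walsh series and to the reduced $C^*$-algebra of any countable group with an infinite abelian subgroup.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. Ulyanov [Ul] asked whether the Fourier series of every $f\in C(\mathbb T)$ has a uniformly convergent rearrangement. The rearrangement may depend on $f$.

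For a trigonometric polynomial $P$, define
$$\mathfrak u(P)=\min_{\text{orderings of the terms}}\ \max_m\big\|\text{sum of the first $m$ terms}\big\|_\infty ,$$
and let $U(N)=\sup\{\mathfrak u(P):\deg P\le N,\ \|P\|_\infty\le1\}$.

**Previous results.** The known results for continuous functions are in the positive direction.

- Révész [Re] proved that every $f\in C(\mathbb T)$ has a rearrangement for which a *subsequence* of the partial sums converges uniformly. He deduced that a positive answer is equivalent to the boundedness of $U$.
- Konyagin [K1, K2] proved that $U(N)=O(\log\log N)$. He obtained a uniformly convergent rearrangement when the modulus of continuity satisfies $\omega(f,\delta)=o(1/\log\log(1/\delta))$, and also when $\widehat f(k)=O(|k|^{-1/2})$.
- Hamm, Hayes and Petrosyan [HHP] gave equivalent formulations in the strong and weak operator topologies.
- Mei and Vargas-Loaiza [MV] extended Révész's subsequence theorem to the reduced $C^*$-algebras of hyperbolic groups and groups of polynomial growth.

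To our knowledge, no unbounded lower bound for $U$ was known.

**New results.** We answer Ulyanov's question in the negative.

**Theorem A.** *Let $G$ be an infinite compact metrizable abelian group, for example the circle or the Cantor group. For every $f$ in a dense $G_\delta$ subset of $C(G)$, every enumeration $(\gamma_i)$ of $\widehat G$ satisfies*
$$\sup_m\Big\|\sum_{i\le m}\widehat f(\gamma_i)\gamma_i\Big\|_\infty=\infty .$$
*For $G=\mathbb T$, the same holds in the space of real-valued continuous functions.*

This also settles the problem for series in the real form $\sum d_k\cos(2\pi kx+\varphi_k)$. Indeed, a uniformly convergent rearrangement of the real form gives one of the complex form.

**Theorem B.** *There is $c>0$ such that $U(N)\ge c\log\log\log N$ for all large $N$. Moreover, there is a real $f\in C(\mathbb T)$ with*
$$\omega(f,\delta)=O\big(1/\log\log\log(1/\delta)\big)$$
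*whose Fourier series has no uniformly convergent rearrangement.*

**Corollary C.** *Let $\Lambda$ be a countable group with an infinite abelian subgroup. There is $f\in C_r^*(\Lambda)$ such that every rearrangement of its Fourier series has partial sums unbounded in operator norm. In particular, the passage to a subsequence in the operator-norm theorem of [MV] is necessary for every infinite group that it covers.*

We do not determine the exact growth of $U(N)$, which now lies between $\log\log\log N$ and $\log\log N$.

**Idea of the proof.** We use frequencies $(\xi,\eta,a,a\eta)$. The quadric $\{(\eta,a,a\eta)\}$ is sparse, but it is ruled by two families of lines. Our polynomial has coefficients $w(X+Y)$, where $w$ is a Fejér weight and $X,Y$ are random.

The main term $X$ is built from both rulings. It defeats any *fixed* ordering with very high probability (§3). There are far too many orderings for a union bound, and the small term $Y$ is there to reduce their number.

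Because the quadric is sparse, bounded polynomials with this spectrum form a set of small metric entropy (§4). So, once $X$ is given, only a few sets of frequencies can carry a bounded subsum, up to small errors. The term $Y$ contains enough randomness to eliminate all these candidates except those that are almost periodic in $\xi$ (§5). The almost periodic sets are so few that the union bound for $X$ succeeds (§6).

Three classical ideas are used. Lemma 3 is a variant of the Olevskii–Bochkarev logarithmic bound for Lebesgue functions (see [Ol]). Lemma 4 uses the $\ell^1+\ell^2$ description of tails of random sums, as in Montgomery-Smith [MS]. Lemma 5 adapts the Riesz product argument for Sidon sets.

## 2. The construction

The letter $c$ and the constants implied by $\lesssim$ and $O(\cdot)$ are positive and absolute.

### 2.1. Notation

We treat two cases at once. Either $\Gamma=\mathbb Z$, in which case we put $r=3$, or $\Gamma=\mathbb F_r[t]$ with $r$ prime. Only the first case is needed for the circle.

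In §§2–6, $G$ is the compact dual of $(\Gamma,+)$, and $e(\gamma x)$ is the pairing of $\gamma\in\Gamma$ with $x\in G$. On the circle, $e(\gamma x)=e^{2\pi i\gamma x}$. The ring $\Gamma$ acts on $G$ by duality.

For each power $m$ of $r$ we fix a set $I_m\subset\Gamma$, a subgroup $G_m\subset G$ and a weight $w_m:I_m\to[0,1]$.

- For $\Gamma=\mathbb Z$, take $I_m=\{|\gamma|<m/2\}$, $G_m=\frac1m\mathbb Z/\mathbb Z$ and $w_m(\gamma)=1-2|\gamma|/(m+1)$.
- For $\Gamma=\mathbb F_r[t]$ and $m=r^d$, let $I_m$ consist of the polynomials of degree less than $d$, let $G_m$ be the annihilator of $t^d\Gamma$, and let $w_m=1$.

In both cases the following hold.

**(a)** $|I_m|=|G_m|=m$, and the elements of $I_m$ restrict to the $m$ distinct characters of $G_m$.

**(b)** $F_m(x)=\frac1m\sum_{\gamma\in I_m}w_m(\gamma)e(\gamma x)$ is nonnegative, and $\sum_{u\in G_m}F_m(x-u)=1$.

**(c)** The mean of $w_m$ is at least $1/2$. For $s>0$, at most $2sm$ elements satisfy $w_m(\gamma)<s$.

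Let $\kappa$ be a large absolute constant, chosen in Lemma 4. Throughout, $C$ is a sufficiently large real number. Put
$$\delta=\exp(-\kappa C),\qquad J=\lceil\delta^{-3}\rceil .$$
Let $b$ be the least power of $r$ with $b\ge\exp(\delta^{-12})$, and set
$$\beta=b^{-5},\qquad R=b^{1000},\qquad n=R^3,\qquad p=n^{2n},\qquad q=p^2 .$$
Note that $C$, $4J$ and $\log n$ are all at most $b$.

Let $\Omega=I_q\times I_p\times I_n$, with points $(\xi,\eta,a)$, cardinality $D=qpn$ and uniform probability measure $\mu$. Norms and inner products of functions on $\Omega$ refer to $\mu$, and $\operatorname{dist}_s$ denotes distance in $L^s(\mu)$. Put $w(\xi,\eta,a)=w_q(\xi)w_p(\eta)w_n(a)$.

For $y\in G^3$ let $\chi_{\eta,a}(y)=e(\eta y_1)e(ay_2)e(a\eta y_3)$. For $v:\Omega\to\mathbb C$ define
$$Tv(x,y)=D^{-1/2}\sum_{(\xi,\eta,a)\in\Omega}v(\xi,\eta,a)\,e(\xi x)\chi_{\eta,a}(y).$$
Then $T$ is an isometry from $L^2(\mu)$ into $L^2(G^4)$. Put
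$$K=\{v:\|Tv\|_\infty\le1\},\qquad \|\sigma\|_*=\sup_{v\in K}|\langle v,\sigma\rangle| .$$

A *chain* is a sequence $\emptyset=E_0\subset E_1\subset\dots\subset E_J=\Omega$ with $\mu(E_j\setminus E_{j-1})\le2/J$ for all $j$. Every ordering of $\Omega$ has a chain among its initial segments. All our results follow from the next statement.

**Proposition 1.** *There is $v\in2K$ such that every chain has a member $E_j$ with $1_{E_j}v\notin CK$.*

### 2.2. The random coefficients

By (a), $L^2(\mu)$ is the orthogonal sum of the $pn$-dimensional spaces
$$H_h=\{e(-\xi h)g(\eta,a):g\text{ arbitrary}\},\qquad h\in G_q .$$
Let $\Pi_h$ be the orthogonal projection onto $H_h$.

A *row* is a set $\{a=a_0\}\subset\Omega$, and a *column* is a set $\{\eta=\eta_0\}\subset\Omega$. Both are called *slices*. A slice $\ell$ has coordinates $(\xi,\gamma)\in I_q\times I_{m_\ell}$. For a row, $\gamma=\eta$ and $m_\ell=p$. For a column, $\gamma=a$ and $m_\ell=n$. Let $\mu_\ell$ be the uniform probability measure on $\ell$. A *random slice* is a uniform row with probability $1/2$, and a uniform column otherwise.

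For $h\in G_q$ and $u\in G_{m_\ell}$ define
$$\phi_{\ell,h,u}=\frac{\sqrt D}{qm_\ell}\,1_\ell\;e(-\xi h)e(-\gamma u)\in H_h .$$
For fixed $\ell$, these functions are orthogonal and have squared norm $1/(qm_\ell)$. Put $y_\ell=y_1+a_0y_3$ for a row and $y_\ell=y_2+\eta_0y_3$ for a column. Direct substitution gives
$$|T(w\phi_{\ell,h,u})(x,y)|\le F_q(x-h)F_{m_\ell}(y_\ell-u).\tag{1}$$

Put $\rho=R/n$. We fix sets $A_h\subset I_n$ of size $R$, for $h\in G_q$, such that for all $a\in I_n$ and all nonzero $d\in G_q$,
$$\Big|\frac{\#\{h:a\in A_h\}}q-\rho\Big|\le\frac\rho n,\qquad \frac{\#\{h:a\in A_h\cap A_{h+d}\}}q\le2\rho^2 .\tag{2}$$
To see that such sets exist, choose them independently and uniformly. By the bounded differences inequality, each of the $nq$ conditions fails with probability at most $2\exp(-cq/n^4)$.

Let $\ell_h$, $h\in G_q$, be independent random slices. Let $\varepsilon_{h,u}$ and $\varepsilon'_{a,h,u}$ be further independent Steinhaus variables, that is, uniform on the unit circle. Identifying $a$ with its row, define
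$$X=\sum_{h\in G_q}X_h,\qquad X_h=\sum_{u}\varepsilon_{h,u}\phi_{\ell_h,h,u},\qquad 
Y=\frac1R\sum_{h\in G_q}\sum_{a\in A_h}\sum_{u\in G_p}\varepsilon'_{a,h,u}\phi_{a,h,u}.$$
By (1), (b) and orthogonality, every realization satisfies
$$wX\in K,\qquad wY\in K,\qquad \|X_h\|_2=q^{-1/2},\qquad \|Y\|_2=R^{-1/2}.\tag{3}$$
We will prove Proposition 1 with $v=w(X+Y)$.

### 2.3. Probabilistic tools

**Convex concentration** (Talagrand [Ta]; see [Me, Corollary 4] for this form). Let $Z=\sum Z_i$, where the $Z_i$ are independent, lie in fixed mutually orthogonal subspaces of a Euclidean space, and have norm at most $\lambda$. If $\Psi$ is convex and $1$-Lipschitz, then
$$\mathbb P\big(|\Psi(Z)-\operatorname{med}\Psi(Z)|\ge t\big)\le4\exp\big(-t^2/(16\lambda^2)\big).$$
In particular, $\Psi(Z)$ is within $8\lambda$ of its median in $L^2(\mathbb P)$. Hence, if $\Psi\ge0$ and $\mathbb E\Psi(Z)^2\ge\alpha^2$ with $\alpha\ge32\lambda$, then
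$$\mathbb P\big(\Psi(Z)\le\alpha/2\big)\le4\exp\big(-\alpha^2/(256\lambda^2)\big).\tag{4}$$

**Sudakov's inequality** [LT, Theorem 3.18]. Let $Z:\Omega\to\mathbb C$ have independent standard complex Gaussian values. If $\mathcal S\subset CK$ is $t$-separated in $L^2(\mu)$, then
$$\log|\mathcal S|\lesssim C^2t^{-2}D\,(\mathbb E\|Z\|_*)^2 .\tag{5}$$

We also use the elementary bound $\mathbb E|\sum\varepsilon_iz_i|^4\le2(\sum|z_i|^2)^2$ for Steinhaus sums.

**Lemma 2.** *Let $s=b^{-98}$. With probability at least $1/2$,*
$$\|X\|_4\le2\qquad\text{and}\qquad \mu\{w|X|<s^4\}\lesssim s .\tag{6}$$

*Proof.* Fix $\omega\in\Omega$. The variables $X_h(\omega)$ are independent and rotation invariant. They satisfy
$$\mathbb E|X_h(\omega)|^2=\frac1{2n}\frac{D}{q^2p}+\frac1{2p}\frac D{q^2n}=\frac1q,\qquad |X_h(\omega)|\le\frac{\sqrt D}q=\sqrt{n/p}.$$
Thus $\mathbb E|X(\omega)|^4\le2+n/p\le3$. The Berry–Esseen theorem for the real part gives $\mathbb P(|X(\omega)|<s)\lesssim s+\sqrt{n/p}\lesssim s$. By (c), $\mu\{w<s^3\}\le6s$. Average over $\omega$ and apply Markov's inequality. ∎

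## 3. A fixed chain fails

Put $\Theta(z)=\min(|z|,|z|^2/\delta)$.

**Lemma 3.** *Let $L\ge2$, let $0\le t_1<\dots<t_L\le1$, and let $k_1,\dots,k_L$ be complex functions on a finite set. Suppose that for all $i<j$,*
$$t_j-t_i\ge\delta(j-i),\qquad \max_u|k_j(u)-k_i(u)|\le t_j-t_i,\qquad \sum_u|k_j(u)-k_i(u)|^2\ge\delta(j-i).$$
*Then*
$$\max_i\sum_u\Theta(k_i(u))\ge\frac{(\delta L)^2}{128}\log\frac L2 .$$

*Proof.* Consider
$$\Sigma=\sum_{i<j}\sum_u\frac{|k_j(u)-k_i(u)|^2}{(t_j-t_i)^2}.$$
For each $d$ we have $\sum_{i\le L-d}(t_{i+d}-t_i)\le d$. By convexity, $\sum_{i\le L-d}(t_{i+d}-t_i)^{-2}\ge(L-d)^3/d^2$. Multiplying by $\delta d$ and summing over $d\le L/2$ gives
$$\Sigma\ge\tfrac18\delta L^3\log(L/2).$$

For an upper bound, assign each term of $\Sigma$ to whichever of $i,j$ has the larger value of $|k_\cdot(u)|$. A term assigned to $i$, with $|j-i|=d$, is at most $\min(1,y^2/d^2)$, where $y=2|k_i(u)|/\delta$. For given $i,u,d$ there are at most two such terms. Since $\sum_{d\ge1}\min(1,y^2/d^2)\le2\min(y,y^2)$, we obtain
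$$\Sigma\le\frac{16}\delta\sum_i\sum_u\Theta(k_i(u)).$$
Compare the two bounds. ∎

**Lemma 4.** *For every fixed chain there is $j$ such that*
$$\mathbb P\big(\operatorname{dist}_2(1_{E_j}wX,CK)\le1/b\big)\le4\exp(-cq/b^2).$$

*Proof.* **Step 1: many slices are filled gradually.** Put $\Delta_j=E_j\setminus E_{j-1}$. Call $j$ *light* for a slice $\ell$ if $\mu_\ell(\Delta_j)\le\delta$, and *heavy* otherwise.

A given $j$ is heavy for at most a fraction $2/(J\delta)$ of the rows, and likewise of the columns. So the points for which $j$ is heavy in both their row and their column have measure at most $4/(J\delta)^2$. The sum of these measures over $j$ is at most $4\delta$. By (c), $\int w^2d\mu\ge1/64$. Hence a random slice satisfies
$$\mathbb E\sum_{j\text{ light for }\ell}\int_{\Delta_j}w^2d\mu_\ell\ \ge\ \frac12\Big(\frac1{64}-4\delta\Big)\ge\frac1{200}.$$
Call $\ell$ *gradual* if the sum inside the expectation is at least $1/400$. This sum never exceeds $1$, so a random slice is gradual with probability at least $1/400$.

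**Step 2: gradual slices have large kernels.** Fix $z\in G^4$ and put
$$k_{\ell,j}(h,u)=T(1_{E_j}w\phi_{\ell,h,u})(z).$$
For $i<j$, the triangle inequality and Parseval's identity on $G_q\times G_{m_\ell}$ give
$$\max_{h,u}|k_{\ell,j}-k_{\ell,i}|\le\mu_\ell(E_j\setminus E_i),\qquad 
\sum_{h,u}|k_{\ell,j}-k_{\ell,i}|^2=\int_{E_j\setminus E_i}w^2d\mu_\ell\le1 .\tag{7}$$

Let $\ell$ be gradual and let $L=\lfloor1/(800\delta)\rfloor$. Go through the light indices in order, closing a group as soon as its $w^2\mu_\ell$-mass reaches $\delta$. Each group has mass less than $2\delta$. This produces $0=j_0<j_1<\dots<j_L$ with
$$\int_{E_{j_i}\setminus E_{j_{i-1}}}w^2d\mu_\ell\ge\delta\qquad(1\le i\le L).$$
By (7), Lemma 3 applies to $t_i=\mu_\ell(E_{j_i})$ and the functions $k_{\ell,j_i}$. It gives the lower bound $c\log(1/\delta)=c\kappa C$. We choose $\kappa$ so that this is at least $2C+4$.

By pigeonholing, there are one index $j$ and a set $\mathcal L$ of slices, of probability $\theta\ge1/(400J)\ge\delta^4$, such that
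$$\sum_{h,u}\Theta(k_{\ell,j}(h,u))\ge2C+4\qquad(\ell\in\mathcal L).\tag{8}$$

**Step 3: a change of measure.** For this $j$ put $g=T(1_{E_j}wX)(z)$. We claim that
$$\mathbb E(|g|-C)_+^2\ge1/b.\tag{9}$$

Generate the slices as follows. Take independent Bernoulli variables $\iota_h$ of mean $\theta$, and independent random slices $\ell'_h$ conditioned to lie in $\mathcal L$. If $\iota_h=1$, use $\ell_h=\ell'_h$. Otherwise use an independent slice conditioned to lie outside $\mathcal L$, with its own Steinhaus variables. Writing $k_{h,u}=k_{\ell'_h,j}(h,u)$, we have
$$g=\sum_h\iota_h\sum_u\varepsilon_{h,u}k_{h,u}+g',$$
where $g'$ has mean zero conditionally on all the $\iota_h$, $\ell'_h$ and $\varepsilon_{h,u}$.

Let $V=\sum_{h,u}|k_{h,u}|^2$. The $\ell_h'$ are identically distributed, so (7) gives $\mathbb EV\le1$ and (8) gives $\mathbb E\sum\Theta(k_{h,u})\ge2C+4$. Also, $V$ is a sum over $h$ of independent variables in $[0,1]$, so $\mathbb EV^2\le2$. On the event $V>1/\delta$ we have $\sum\Theta(k_{h,u})\le V/\delta\le V^2$. Therefore
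$$\mathbb E\Big[1_{\{V\le1/\delta\}}\sum_{h,u}\Theta(k_{h,u})\Big]\ge2C+2.\tag{10}$$

Put $\tau=\theta\delta$ and $\mathcal H=\{h:\max_u|k_{h,u}|\ge\tau\}$. Then $|\mathcal H|\le V/\tau^2$. Define the nonnegative variable
$$\Xi=1_{\{V\le1/\delta\}}\prod_{h\in\mathcal H}\frac{\iota_h}\theta\ \prod_{h,u}\Big(1+\operatorname{Re}\frac{\varepsilon_{h,u}k_{h,u}}{\max(|k_{h,u}|,\tau)}\Big).$$
Let $\mathbb E'$ denote expectation given all the $\ell'_h$. On the event $V\le1/\delta$ we have $\mathbb E'\Xi=1$ and $V/\tau^2\le\delta^{-11}$, so
$$\mathbb E'\Xi^2\le\theta^{-|\mathcal H|}\exp(V/\tau^2)\le\exp(\delta^{-12})\le b .$$
On the same event, the identity $\mathbb E[\varepsilon\operatorname{Re}(\varepsilon\zeta)]=\bar\zeta/2$ gives
$$\mathbb E'[\Xi g]=\frac12\sum_{h\in\mathcal H}\sum_u\frac{|k_{h,u}|^2}{\max(|k_{h,u}|,\tau)}+\frac\theta2\sum_{h\notin\mathcal H}\sum_u\frac{|k_{h,u}|^2}\tau\ \ge\ \frac12\sum_{h,u}\Theta(k_{h,u}).$$
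By (10) and Cauchy–Schwarz,
$$C+1\le\mathbb E[\Xi|g|]\le C+\big(b\,\mathbb E(|g|-C)_+^2\big)^{1/2}.$$
This proves (9).

**Step 4: concentration.** For each $z$, (9) holds for some $j\in\{1,\dots,J\}$. Sum over $j$ and integrate over $z$. Since $\operatorname{dist}_2(v,CK)\ge\|(|Tv|-C)_+\|_{L^2(G^4)}$, some $j$ satisfies
$$\mathbb E\operatorname{dist}_2(1_{E_j}wX,CK)^2\ge\frac1{Jb}\ge\frac4{b^2}.$$
This distance is a convex $1$-Lipschitz function of $X=\sum X_h$, and $X_h\in H_h$. Apply (4) with $\lambda=q^{-1/2}$ and $\alpha=2/b$. ∎

## 4. The set $K$ is thin

Let $S$ be the span of the characters $\chi_{\eta,a}$ with $\eta\in I_p$ and $a\in I_n$. For $\psi\in S$ put
$$\|\psi\|_{S^*}=\sup\{|\langle g,\psi\rangle_{L^2(G^3)}|:g\in S,\ \|g\|_\infty\le1\}.$$
By (a), $\langle v,\sigma\rangle=\frac1q\sum_{x\in G_q}\langle Tv(x,\cdot),T\sigma(x,\cdot)\rangle$. Hence
$$\|\sigma\|_*\le\frac1q\sum_{x\in G_q}\|T\sigma(x,\cdot)\|_{S^*}.\tag{11}$$

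The next lemma is the only place where the frequency coordinate $a\eta$ is needed.

**Lemma 5.** *Let $\psi_a=\sum_{\eta\in I_p}\zeta_a(\eta)\chi_{\eta,a}$, $a\in I_n$, be independent random polynomials of mean zero. Suppose that $\mathbb E\,\zeta_a(\eta)\overline{\zeta_a(\eta')}=0$ for $\eta\ne\eta'$. Suppose also that, for some $B>0$ and $\nu\ge2$,*
$$\mathbb E|\zeta_a(\eta)|^2\le\frac{nB^2}p\quad\text{for all }a,\eta,\qquad 
\sum_a\mathbb E|\psi_a(y)|^\nu\le B^\nu\quad\text{for all }y .$$
*Then $\mathbb E\|\sum_a\psi_a\|_{S^*}\le16B$.*

*Proof.* By scaling, assume $B=1$. Define
$$Q(y)=2\int_0^1e^{-2\pi it}\prod_a\Big(1+\operatorname{Re}\big(e^{2\pi it}\psi_a(y)\big)\Big)\,dt .$$
For real $x$ we have $|1+x|\le1+x+2|x|^\nu$. Independence and the mean zero assumption therefore give
$$\mathbb E|Q(y)|\le2\prod_a\big(1+2\mathbb E|\psi_a(y)|^\nu\big)\le2\exp(2)<15 .$$

For $\epsilon\in\{-1,0,1\}^{I_n}$, write $|\epsilon|=\sum|\epsilon_a|$ and $\psi^\epsilon=\prod_{\epsilon_a=1}\psi_a\prod_{\epsilon_a=-1}\overline{\psi_a}$. Expanding the product gives
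$$Q=\sum_a\psi_a+\sum_{\substack{\sum\epsilon_a=1\\ |\epsilon|\ge3}}2^{1-|\epsilon|}\psi^\epsilon .$$

Fix $\epsilon$ in the second sum. The monomials of $\psi^\epsilon$ are indexed by tuples $(\eta_a)_{a\in\operatorname{supp}\epsilon}$. Their coefficients are orthogonal in $L^2(\mathbb P)$, and each has second moment at most $(n/p)^{|\epsilon|}$.

Put $a^*=\sum\epsilon_aa$. The monomial indexed by $(\eta_a)$ has frequency $(\sum\epsilon_a\eta_a,\ a^*,\ \sum\epsilon_aa\eta_a)$. Its character can lie in $S$ only if
$$\sum_a\epsilon_a(a-a^*)\eta_a=0 .$$
Some $a$ in the support of $\epsilon$ differs from $a^*$, and $\Gamma$ is an integral domain. So this equation has at most $p^{|\epsilon|-1}$ solutions. With $\Pi_S$ the orthogonal projection onto $S$, it follows that $\mathbb E\|\Pi_S\psi^\epsilon\|_2^2\le n^n/p=n^{-n}$. Therefore
$$\mathbb E\Big\|\sum_a\psi_a\Big\|_{S^*}\le\mathbb E\|Q\|_1+\sum_\epsilon\mathbb E\|\Pi_S\psi^\epsilon\|_2\le15+3^nn^{-n/2}\le16 .\qquad∎$$

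**Corollary 6.** *If $\mathcal S\subset CK$ is $t$-separated in $L^2(\mu)$, then $\log|\mathcal S|\lesssim b^3t^{-2}qp$.*

*Proof.* Let $Z$ be the Gaussian vector in (5). For fixed $x$ we have $TZ(x,\cdot)=\sum_a\psi_a$, where all the $\zeta_a(\eta)$ are independent complex Gaussians of variance $1/(pn)$. Each $\psi_a(y)$ is then a complex Gaussian of variance $1/n$. So Lemma 5 applies with $\nu=\log n$ and $B=3\sqrt{(\log n)/n}$.

By (11), $\mathbb E\|Z\|_*\lesssim\sqrt{(\log n)/n}$. Now use (5) and $C^2\log n\le b^3$. ∎

## 5. Bounded subsums come from almost periodic sets

Define the compact convex set
$$\mathcal A=\Big\{N:\Omega\to\mathbb C\ :\ \sum_{h\in G_q}\|\Pi_hN\|_2\le n\Big\}.$$
Call $E\subset\Omega$ *simple* if $\operatorname{dist}_1(w1_E,\mathcal A)\le2\beta$. This notion does not depend on $X$ or $Y$.

**Lemma 7.** *Fix $v:\Omega\to\mathbb C$ and $M:\Omega\to[0,1]$ with $\operatorname{dist}_1(M,\mathcal A)\ge\beta$. Then*
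$$\mathbb P\big(\operatorname{dist}_{4/3}(v+MY,CK)\le c\beta R^{-1/2}\big)\le4\exp(-c\beta^2Rqp).$$

*Proof.* By Hahn–Banach there is $W:\Omega\to\mathbb C$ with $|W|\le1$ and
$$\operatorname{Re}\langle M,W\rangle\ge\beta+\sup_{N\in\mathcal A}\operatorname{Re}\langle N,W\rangle=\beta+n\max_h\|\Pi_hW\|_2 .$$
The left side is at most $1$, so $\|\Pi_hW\|_2\le1/n$ for all $h$. Write
$$W=\sum_he(-\xi h)W_h(\eta,a),\qquad \pi_a(h)=\frac1p\sum_\eta|W_h(\eta,a)|^2 .$$
Then
$$\sum_h|W_h(\eta,a)|^2\le1,\qquad \sum_h\pi_a(h)\le1,\qquad \pi_a(h)\le n\|\Pi_hW\|_2^2\le\frac1n.\tag{12}$$

We test against $\sigma=WY$. Each value of $Y$ is a Steinhaus sum with second moment
$$\mathbb E|Y(\xi,\eta,a)|^2=\frac n{R^2}\cdot\frac{\#\{h:a\in A_h\}}q .$$
By (2), this differs from $1/R$ by at most $1/(nR)$. Hence
$$\operatorname{Re}\mathbb E\langle v+MY,\sigma\rangle\ge\frac{\beta-1/n}R,\qquad \mathbb E\|\sigma\|_4^4\lesssim R^{-2}.\tag{13}$$

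Next we bound $\|\sigma\|_*$. For $x\in G_q$, property (a) gives $T\sigma(x,\cdot)=\sum_a\psi_a$ with coefficients
$$\zeta_a(\eta)=\frac1{Rp}\sum_{h:\,a\in A_h}\ \sum_{u\in G_p}\varepsilon'_{a,h,u}W_{x-h}(\eta,a)e(-\eta u).$$
The $\psi_a$ are independent and have mean zero. Summation over $u$ shows that distinct coefficients of $\psi_a$ are uncorrelated, and that
$$\mathbb E|\zeta_a(\eta)|^2\le\frac1{R^2p},\qquad \mathbb E|\psi_a(y)|^2=\frac{V_a(x)}{R^2},\qquad\text{where } V_a(x)=\sum_{h:\,a\in A_h}\pi_a(x-h).$$
Each $\psi_a(y)$ is a Steinhaus sum. So Lemma 5 applies with $\nu=4$ and
$$B=R^{-1}\Big(n^{-2}+2\sum_aV_a(x)^2\Big)^{1/4}.$$
By (2) and (12),
$$\frac1q\sum_xV_a(x)^2=\sum_{d,d'}\pi_a(d)\pi_a(d')\,\frac{\#\{x:a\in A_{x-d}\cap A_{x-d'}\}}q\le2\rho^2+\frac{2\rho}n\le4\rho^2 .$$
Since $n\rho^2=1/R$, (11) and Jensen's inequality yield
$$\mathbb E\|\sigma\|_*\lesssim R^{-5/4}.\tag{14}$$

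Let $\Psi=\operatorname{dist}_{4/3}(v+MY,CK)$. By Hölder's inequality,
$$\operatorname{Re}\langle v+MY,\sigma\rangle\le C\|\sigma\|_*+\Psi\|\sigma\|_4 .$$
Take expectations and use (13), (14) and Cauchy–Schwarz. Both $CR^{-1/4}$ and $1/n$ are $o(\beta)$ as $C\to\infty$, so
$$(\mathbb E\Psi^2)^{1/2}\ge c\beta R^{-1/2}.$$

The function $\Psi$ is convex in $Y$ and $1$-Lipschitz for the $L^2$ norm. Also, $Y$ is a sum of independent orthogonal vectors of norm $\lambda=1/(R\sqrt{qp})$. Now (4) proves the lemma. ∎

**Lemma 8.** *For every realization of $X$ satisfying (6), there is a realization of $Y$ such that every $E\subset\Omega$ with $1_Ew(X+Y)\in CK$ is simple.*

*Proof.* Fix $X$. Recall that $s=b^{-98}$, and put $t=s^5=b^{-490}$. Call $E$ a *candidate* if
$$\operatorname{dist}_2(1_EwX,CK)\le R^{-1/2}=b^{-500}.$$
Choose a maximal family $\mathcal N$ of candidates for which the vectors $1_EwX$ have pairwise $L^2$ distances greater than $t$. This family depends only on $X$. The nearest points of $CK$ to these vectors are $t/2$-separated, so Corollary 6 gives
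$$\log|\mathcal N|\lesssim b^{983}qp .$$

On the other hand, $\beta^2R=b^{990}$. Apply Lemma 7 with $M=w1_{E'}$ and $v=MX$, and take a union bound over $E'\in\mathcal N$. We obtain a realization of $Y$ such that, for all $E'\in\mathcal N$,
$$\operatorname{dist}_1(w1_{E'},\mathcal A)\ge\beta\quad\Longrightarrow\quad \operatorname{dist}_{4/3}\big(1_{E'}w(X+Y),CK\big)>c\,b^{-505}.\tag{15}$$

Suppose that $1_Ew(X+Y)\in CK$. By (3), $E$ is a candidate. By maximality there is $E'\in\mathcal N$ such that $\Delta=E\triangle E'$ satisfies $\|1_\Delta wX\|_2\le t$. By (6),
$$\mu(\Delta)\le\mu\{w|X|<s^4\}+t^2s^{-8}\lesssim s .$$
Because the difference of the two subsums is supported on this small set, Hölder's inequality gives a gain in $L^{4/3}$:
$$\operatorname{dist}_{4/3}\big(1_{E'}w(X+Y),CK\big)\le\|1_\Delta w(X+Y)\|_{4/3}\le\mu(\Delta)^{1/4}\,(t+R^{-1/2})\lesssim b^{-514}.$$
Now (15) forces $\operatorname{dist}_1(w1_{E'},\mathcal A)<\beta$. Since $\mu(\Delta)\le\beta$, the set $E$ is simple. ∎

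## 6. Proof of Proposition 1

**Counting simple chains.** Given $N\in\mathcal A$, discard the components $\Pi_hN$ of norm at most $\beta^2/n$. This changes $N$ by at most $\beta$ in $L^2$, and leaves at most $n^2/\beta^2\le n^3$ components.

There are at most $q^{n^3}$ sums of $n^3$ of the spaces $H_h$. In each sum, the ball of radius $n$ has a $\beta$-net of size at most $(3n/\beta)^{2n^4p}$. So there is a set $\mathcal N_0$, with $\log|\mathcal N_0|\le n^5p$, such that
$$\operatorname{dist}_1(w1_E,\mathcal N_0)\le4\beta\qquad\text{for every simple }E .$$

Assign such an approximant to each simple set. Classify the chains of simple sets by their $J$-tuples of approximants, and pick one chain from each class. This gives a deterministic family $\mathcal F$ of chains with $\log|\mathcal F|\le n^6p$. For every chain $(E_j)$ of simple sets, some $(E'_j)\in\mathcal F$ satisfies
$$\|w1_{E_j}-w1_{E'_j}\|_1\le8\beta\qquad\text{for all }j.\tag{16}$$

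**Choosing $X$ and $Y$.** We have $q/b^2=p^2/b^2$, which is far larger than $n^6p$. By Lemma 2, Lemma 4 and a union bound over $\mathcal F$, there is a realization of $X$ that satisfies (6) and
$$\max_j\operatorname{dist}_2(1_{E'_j}wX,CK)>1/b\qquad\text{for every }(E'_j)\in\mathcal F.\tag{17}$$
Fix this $X$ and choose $Y$ by Lemma 8. Put $v=w(X+Y)$, which lies in $2K$ by (3).

**Conclusion.** Suppose a chain satisfies $1_{E_j}v\in CK$ for every $j$. By Lemma 8, all its members are simple. Take $(E_j')\in\mathcal F$ as in (16). The differences in (16) are bounded pointwise by $1$, so for every $j$,
$$\begin{aligned}\operatorname{dist}_2(1_{E'_j}wX,CK)&\le\|w1_{E'_j}-w1_{E_j}\|_4\|X\|_4+\|Y\|_2\\ &\le2(8\beta)^{1/4}+R^{-1/2}<1/b .\end{aligned}$$
This contradicts (17). ∎

## 7. Proofs of the main results

Let $v$ be as in Proposition 1. The polynomial $P=Tv/2$ on $G^4$ satisfies
$$\|P\|_\infty\le1,\qquad \mathfrak u(P)\ge C/2.\tag{18}$$

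### Proof of Theorem B

Take $\Gamma=\mathbb Z$. Then $P$ has degree at most $q$ in each of its four variables. Put $m=51q$ and
$$\widetilde P(x)=P(x,mx,m^2x,m^3x).$$
Distinct terms of $P$ give distinct frequencies of $\widetilde P$, and $\deg\widetilde P\le m^4$.

Every $z\in[0,1)^4$ is within $1/m$, in each coordinate, of a point of the curve $(x,mx,m^2x,m^3x)$ in $\mathbb T^4$: take $x=\sum_{i=1}^4\lfloor mz_i\rfloor m^{-i}$. Since $8\pi q/m<1/2$, Bernstein's inequality shows that every subsum of $P$ attains at least half of its supremum norm on this curve. Hence $U(m^4)\ge C/4$.

Our parameters satisfy $\log m\lesssim n\log n$ and $\log n\lesssim\delta^{-12}$. Therefore
$$\log\log\log m^4\le12\kappa C+O(1).$$
As $C$ is any sufficiently large real number and $U$ is nondecreasing, the lower bound for $U$ follows.

For the second assertion let $N_k=\lceil\exp\exp\exp2^k\rceil$. For large $k$, choose $P_k$ of degree at most $N_k$ with $\|P_k\|_\infty\le1$ and $\mathfrak u(P_k)\ge c_02^k$, where $c_0>0$ is absolute. Define
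$$f(x)=\sum_k2^{-k}\operatorname{Re}\big(e(3N_kx)P_k(x)\big).$$
Bernstein's inequality gives $\omega(f,t)\lesssim\sum_k2^{-k}\min(1,N_kt)$. The terms with $N_k\le t^{-1/2}$ contribute $O(t^{1/2})$. The others contribute $O(1/\log\log\log(1/t))$.

Suppose the partial sums $S_i$ of some rearrangement converge uniformly. Choose $i_0$ with $\|S_i-S_{i_0}\|_\infty<c_0/6$ for all $i\ge i_0$. Choose $k$ so large that none of the first $i_0$ frequencies lies in $[N_k,5N_k]$.

A modulated de la Vallée Poussin kernel has $L^1$ norm at most $3$, and Fourier transform equal to $1$ on $[2N_k,4N_k]$ and $0$ outside $[N_k,5N_k]$. Convolving it with the functions $S_i-S_{i_0}$ gives all the partial sums of one ordering of $2^{-k-1}e(3N_kx)P_k(x)$. Thus $2^{-k-1}\mathfrak u(P_k)<c_0/2$, a contradiction. ∎

### Proof of Theorem A

Now $G$ is any infinite compact metrizable abelian group. We first show that $\mathfrak u$ is unbounded on the polynomials in the unit ball of $C(G)$.

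Suppose $\widehat G$ has bounded exponent. Then, for some prime $r$, it contains an infinite direct sum of copies of $\mathbb Z/r$, and so a copy of $\mathbb F_r[t]^4$. An embedding of dual groups preserves supremum norms of polynomials, so (18) applies.

Otherwise, for each $N$ there is a character whose order is infinite or at least $13N$. View it as a map $G\to\mathbb T$. Its range is $1/(13N)$-dense. Composing a polynomial of degree at most $N$ with this map keeps its frequencies distinct. By Bernstein's inequality, it reduces the norm of each subsum by a factor of at most $2$. So Theorem B applies.

Fix $A>0$, a polynomial $g$ and $\epsilon>0$. Choose a polynomial $P$ with $\|P\|_\infty\le\epsilon$ and $\mathfrak u(P)>2A+1$. There is a polynomial $V$ with $\|V\|_1\le2$ and $\widehat V=1$ on the spectrum of $P$ [Ru, Theorem 2.6.8]. After multiplying $P$ and $V$ by a common character, we may assume that $V$ and $g$ have disjoint spectra.

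Put $f_0=g+P$. Write $S_E$ for the Fourier sum over a finite set $E\subset\widehat G$. Then $V*S_Ef_0=S_EP$. For $f\in C(G)$ it follows that
$$2\|S_Ef\|_\infty\ge\|S_EP\|_\infty-\|\widehat V\|_{\ell^1}\|f-f_0\|_\infty .$$
So for all $f$ in a neighbourhood of $f_0$, every enumeration of $\widehat G$ has a partial sum of norm greater than $A$. The functions with this property therefore contain a dense open set. Intersect these open sets over $A\in\mathbb N$ and apply Baire's theorem.

For real functions on $\mathbb T$, take $g$ real, move the spectrum of $V$ into the positive integers, and use $f_0=g+2\operatorname{Re}P$. ∎

### Proof of Corollary C

Let $\Lambda_0\subset\Lambda$ be an infinite abelian subgroup. The inclusion
$$C(\widehat{\Lambda_0})=C_r^*(\Lambda_0)\subset C_r^*(\Lambda)$$
is isometric and preserves Fourier coefficients. Every enumeration of $\Lambda$ induces one of $\Lambda_0$, so Theorem A gives the required element.

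Infinite hyperbolic groups contain elements of infinite order. So do infinite finitely generated groups of polynomial growth, since they are virtually nilpotent by Gromov's theorem. ∎
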